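\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\BF}{B_{\mathrm F}}
\newcommand{\kTF}{k_{\mathrm{TF}}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\vs}{v_{\mathrm s}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1:}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Momentum Distribution of the Electron Gas\\ in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
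We study the exact ground states of the three-dimensional electron gas (jellium) in the thermodynamic limit, at a fixed small value of the density parameter $r_s$. We prove that every occupation number differs from that of the free gas by at most $Cr_s^{2-\varepsilon}(|q|^2/k_{\mathrm F}^2-1)^{-2}$. Hence the momentum distribution falls from nearly one to nearly zero within a shell of relative width $r_s^{1-\varepsilon}$ around the free Fermi sphere. On the scale of the Thomas--Fermi momentum, and somewhat below it, we show that its local averages are given by the formula of Daniel and Vosko. This yields the quasiparticle weight $Z=1-0.177\,r_s+o(r_s)$. The proof combines the equations of motion with volume-independent screening estimates.
\end{abstract}

\section{Introduction and Main Result}

Let $N$ electrons move on the torus $\mathbb T_L:=(\mathbb R/L\mathbb Z)^3$ in a uniform neutralizing background. We choose units in which the free gas has Fermi momentum one, so that $N/L^3=\bar\rho:=1/(3\pi^2)$. The Hamilton operator on $\bigwedge^NL^2(\mathbb T_L;\mathbb C^2)$ is
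\begin{equation}\label{eq:H}
H:=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}v(x_i-x_j)\;,\qquad
v(x):=\frac1{L^3}\sum_{k\in\frac{2\pi}L\mathbb Z^3\setminus\{0\}}\frac{\alpha}{|k|^2}\,e^{ik\cdot x}\;.
\end{equation}
The coupling constant is $\alpha=8\pi(4/9\pi)^{1/3}r_s$, where $r_s$ is the Wigner--Seitz radius in units of the Bohr radius. Small $\alpha$ thus means high density. We are interested in the \emph{thermodynamic limit}, in which $N\to\infty$ at fixed $\alpha$.

For $\alpha=0$ the electrons fill the Fermi ball $\BF:=\{|q|\le1\}$, up to a boundary effect. Given a normalized ground state $\Psi$ of $H$, we measure the deviation from this step profile by
\begin{equation}
n_q:=\begin{cases}\ev{\Psi,a_q^*a_q\Psi}&\text{for }q\notin\BF\;,\\ 1-\ev{\Psi,a_q^*a_q\Psi}&\text{for }q\in\BF\;,\end{cases}
\qquad\text{and we write}\qquad e_q:=|q|^2-1\;.
\end{equation}
Here $a_q$ annihilates an electron with momentum $q$ and a fixed spin. Fermi liquid theory predicts that the step survives the interaction with a reduced height $Z$, the \emph{quasiparticle weight} \cite{Mig57}, and that it stays at $|q|=1$ (\emph{Luttinger's theorem} \cite{Lut60}). Daniel and Vosko \cite{DV60} computed $n_q$ and $Z$ for small $r_s$ in the random phase approximation.

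The rigorous theory of the random phase approximation has been developed mainly in the mean-field scaling limit, which in our units is the joint limit $\alpha\sim N^{-2/3}\to0$. There the correlation energy is known \cite{BNPSS20,BNPSS21,BPSS23,CHN23,CHN24}. Benedikter and Lill \cite{BL23} computed the momentum distribution of a bosonized trial state in this regime. They extrapolated the result formally to infinite volume and raised the question of whether it holds for the ground state. Trial states for the Coulomb potential were treated in \cite{BLN25}; see also \cite{OY25}. In the thermodynamic limit, the energy of \eqref{eq:H} was determined to Hartree--Fock precision in \cite{GS94}, and an upper bound on the correlation energy for smooth potentials was proven in \cite{BLPS26}. Averages of $n_q$ in a trial state for the dilute gas were computed in \cite{BGLL26}. The construction of a zero-temperature Fermi liquid in \cite{FKT04} concerns two dimensions, short-range forces, and an asymmetric Fermi curve.

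In this paper we treat the true ground state, with the Coulomb interaction, uniformly in the volume. Constants $C,c>0$ never depend on $\alpha$, $N$, $\Psi$, or $q$. Our first result bounds every single occupation number.

\begin{theorem}[Fermi Surface]\label{thm:fermi}
There are $\alpha_0>0$ and a function $N_0(\alpha)$ with the following property. Let $0<\alpha\le\alpha_0$ and $N\ge N_0(\alpha)$, and let $\Psi$ be any ground state of \eqref{eq:H}. Then for every $\varepsilon>0$ and all $q\in\frac{2\pi}L\mathbb Z^3$,
\begin{equation}\label{eq:main1}
n_q\le C_\varepsilon\,\frac{\alpha^{2-\varepsilon}}{e_q^2}\;.
\end{equation}
\end{theorem}

So the transition from occupied to empty modes takes place within a distance $\alpha^{1-\varepsilon}$ of the free Fermi sphere. The correlations that determine $Z$ live on the much larger scale of the Thomas--Fermi momentum $\kTF$. To describe them we define
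\[
\kappa:=\sqrt\alpha\;,\qquad \kTF:=\frac{\kappa}{\sqrt2\,\pi}\;,\qquad Q(\mu):=1-\mu\arctan(1/\mu)\;,
\]
\begin{equation}\label{eq:D}
\cD(s):=\int_s^\infty\frac{\di k}k\int_0^\infty\frac{\di\mu}{1+\mu^2}\left[\frac{Q(s\mu/k)}{k^2+Q(s\mu/k)}-\frac{Q(\mu)}{k^2+Q(\mu)}\right].
\end{equation}

\begin{theorem}[Daniel--Vosko Formula]\label{thm:DV}
There is $\delta>0$ such that the following holds in the setting of Theorem~\ref{thm:fermi}, with $M:=\alpha^{-\delta}$. Let $f\in C^4(\mathbb R^3)$ be supported in $\{\kappa/M\le|e_q|\le\kappa M\}$, with $|\partial^\beta f|\le(M/\kappa)^{|\beta|}$ for $|\beta|\le4$. Then
\begin{equation}\label{eq:main2}
\bigg|\frac1{L^3}\sum_qf(q)\bigg(n_q-\frac{\alpha}{8\pi^3}\,\cD\Big(\frac{|e_q|}{2\kTF}\Big)\bigg)\bigg|\le C\alpha\kappa M^{-2}\;.
\end{equation}
\end{theorem}

The error is subleading even for a shell of thickness $\kappa/M\ll\kTF$ at the inner edge of this range. We can therefore read off the height of the step.

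\begin{corollary}[Quasiparticle Weight]\label{cor:Z}
Let $\Delta:=\kappa M^{-1/2}$, let $\bar n_\pm$ be the mean of $n_q$ over the shell $\Delta\le\pm e_q\le2\Delta$, and let $Z:=1-\bar n_+-\bar n_-$. Then, as $\alpha\to0$, uniformly in $N\ge N_0(\alpha)$ and in $\Psi$,
\begin{equation}\label{eq:Z}
Z=1-z_1r_s+o(r_s)\;,\qquad z_1:=\frac1{\pi^2}\Big(\frac4{9\pi}\Big)^{1/3}\int_0^\infty\frac{-\log Q(\mu)}{1+\mu^2}\di\mu\approx0.177\;.
\end{equation}
\end{corollary}

We do not claim an exact discontinuity at fixed $\alpha$. The Kohn--Luttinger instability \cite{KL65} is expected to round off the step, and it was conjectured in \cite{BL23} that this can only happen far below the scale on which Fermi liquid behavior is seen. Our results prove such a separation of scales for jellium: the step has width at most $\alpha^{1-\varepsilon}$, while the profile \eqref{eq:D} has width $\alpha^{1/2}$. The true width is expected to be exponentially small. This remains open, as does a version of \eqref{eq:main2} for a single mode.

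\subsection{Comparison with the Physics Literature}

The profile \eqref{eq:D} is the high-density form of the result of \cite{DV60} near the Fermi surface, and $z_1$ is the standard value of the random phase approximation; see \cite{Zie09} for a review. Our derivation in Section~\ref{sec:DV} passes through the expression
\[
\int_{|q-k|\le1}\frac{\di^3k}{(2\pi)^3}\,\frac{\hat v(k)}{2\pi|k|}\int_0^\infty\frac{x^2-\mu^2}{(x^2+\mu^2)^2}\,\frac{\kTF^2Q(\mu)}{|k|^2+\kTF^2Q(\mu)}\di\mu\;,\qquad x:=\frac{e_q-e_{q-k}}{2|k|}\;.
\]
The first factor of the inner integrand has integral zero. Hence, for $|k|\ll1$ and with two spin states in the screening term, this is the formula extrapolated in \cite[Sect.~1.1]{BL23}. The factor of two discussed there does not appear here. Since $\cD(s)$ decays like $s^{-2}$, the bound \eqref{eq:main1} is optimal for $\kappa\le|e_q|\le\kappa M^{1/2}$, up to the factor $\alpha^{-\varepsilon}$.

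\section{Notation}

All statements are meant for $\alpha$ small and $L$ large depending on $\alpha$. We write $\int_k:=L^{-3}\sum_k$ and $\hat u(k):=\int e^{-ik\cdot x}u(x)\di x$. Norms and convolutions in momentum space refer to $\int_k$. When the summand is explicit, we replace $\int_k$ by $(2\pi)^{-3}\int\di^3k$ without comment.

\paragraph{Second quantization} We extend $H$ to Fock space and denote its interaction term by $V$. Let $\cN$ be the number operator, let $E_{N'}$ be the ground state energy of $N'$ particles, and set
\[
K:=H-E_N-(\cN-N)\;,\qquad h:=-\Delta-1\;.
\]
We use the field $\psi(x):=L^{-3/2}\sum_pe^{ip\cdot x}a_p$, its restriction $\psi_D$ to a set $D$ of momenta, and $a(f):=\int\bar f\psi$. The density is $\rho:=\psi^*\psi$, with modes $\rho_k:=\sum_pa^*_{p-k}a_p$ and fluctuation $\delta\rho:=\rho-\bar\rho$. The spin index is suppressed; it is summed over in densities and energies. The symbol $A^\sharp$ stands for $A$ or $A^*$.

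Since $H$ and $a_q^*a_q$ commute with the total momentum, we may assume that $\Psi$ is a momentum eigenvector. We write $\ev A:=\ev{\Psi,A\Psi}$ and
\[
S(k):=L^{-3}\|\rho_k\Psi\|^2\;,\qquad \tau:=\int_q|e_q|n_q\;.
\]
If $\Theta(x)$ denotes the translates of an operator and $\Theta_q:=L^{-3/2}\int e^{-iq\cdot x}\Theta(x)\di x$, then
\begin{equation}\label{eq:planch}
\int_q|\hat\chi(q)|^2\|\Theta_q\Psi\|^2=\|(\chi*\Theta)(0)\Psi\|^2\;.
\end{equation}
An \emph{excitation field} $c(x)$ with momenta in $D$ is $g(-i\nabla)\psi(x)$ with $|g|\le1_D$ if $D\subset\BF^c$, and the adjoint of such a field if $D\subset\BF$. It satisfies $\|c(x)\|^2\le\int_{p\in D}1$ and $\|c(x)\Psi\|^2\le\int_{p\in D}n_p$.

\paragraph{Random variables} We regard a symmetric function $F$ of the positions both as a multiplication operator and as a random variable with law given by $|\Psi|^2$. An example is the number $N(B)$ of particles in a set $B$. We put $\|F\|_p:=\ev{|F|^p}^{1/p}$. For real Lipschitz $F$,
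\begin{equation}\label{eq:IMS}
\ev{F\Psi,KF\Psi}=\ev{\Gamma(F)}\;,\qquad \Gamma(F):=\sum_j|\nabla_{x_j}F|^2\;.
\end{equation}
As is customary in random matrix theory, $F\prec b$ means that $\|F\|_p\le C_{p,\varepsilon}\alpha^{-\varepsilon}b$ for all $p<\infty$ and $\varepsilon>0$. We use this notation also for numbers. If $F\prec b$, the event $|F|>\alpha^{-\varepsilon}b$ has probability $O(\alpha^n)$ for every $n$. We call terms of this size \emph{negligible} and often omit them.

\paragraph{Potentials} For $u\in L^2(\mathbb T_L)$ with mean zero, let
\[
\phi_u:=u*\rho\;,\qquad R_u(f):=\int\bar f\phi_u\psi\;,\qquad X_u(z):=\Big(\int_{B(z,1)}|\phi_u|^2\Big)^{1/2}+\alpha\big(1+N(B(z,1))\big)\;.
\]
The Fourier modes of $\phi_u\psi$ are $R_{u,q}=\int_k\hat u(k)\rho_ka_{q-k}$. Those of $\phi_u\psi_D$ have the same form, with $\hat u(k)$ replaced by $\hat u(k)1_D(q-k)$. We drop the index $u$ if $u=v$. Then $\phi$ is the electric potential, and $-\Delta\phi=\alpha\,\delta\rho$ on the $N$-particle sector. Fix a smooth radial function $0\le\zeta\le1$ that is supported in $B(0,1)$ and equals one on $B(0,1/2)$. The indices ``$\le b$'' and ``$>b$'' refer to $\hat u=\zeta(\cdot/b)\hat v$ and $\hat u=(1-\zeta(\cdot/b))\hat v$.

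Fix also a smooth radial $\theta_1\ge0$ with $\int\theta_1^2=1$, which is positive exactly on the open unit ball and constant near the origin. Let
\[
w_r:=r^{-3}\theta_1(\cdot/r)^2\;,\qquad G_r:=w_{2r}*w_{2r}\;,\qquad\tilde\phi:=G_1*\phi\;.
\]
If $W$ is a radial probability density supported in $B(0,r)$, Newton's theorem gives
\begin{equation}\label{eq:newton}
v-W*v=u-L^{-3}\textstyle\int u\qquad\text{with}\qquad 0\le u(x)\le\alpha|x|^{-1}1(|x|\le r)\;.
\end{equation}
For $W=G_1$ we call this function $\vs$. It satisfies $\vs(x)\ge c\alpha/|x|$ for $|x|\le2$.

\section{Strategy of Proof}

Both theorems start from the equation of motion
\begin{equation}\label{eq:eom}
[a(f),K]=a(hf)+R(f)\;,\qquad\text{so}\qquad (K+e_q)a_q\Psi=-R_q\Psi\;,\quad (K-e_q)a_q^*\Psi=R_q^*\Psi\;.
\end{equation}
In Section~\ref{sec:energy} we locate the chemical potential, which shows that $K$ is almost non-negative on the sectors with $N\pm1$ particles. We also show that $\|R_q^\sharp\Psi\|\le C\|\phi(0)\|_2+C\alpha$. No spectral gap is needed. Theorem~\ref{thm:fermi} is thereby reduced to $\|\phi(0)\|_2\prec\alpha$.

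\paragraph{Screening} The energy controls only $\nabla\phi$, so the difficulty lies in the long wavelengths. In Section~\ref{sec:screening} we mix $\Psi$ locally with a free Fermi gas of adjustable density. This cannot lower the energy, and a bootstrap then gives $\tilde\phi\prec\kappa$. With this control of all moments, the balance of forces yields the sharp variance of $\phi$ in Section~\ref{sec:fermi}.

\paragraph{The Random Phase Approximation} For Theorem~\ref{thm:DV} we need the spectral measure of $K$ in $\rho_k\Psi$. In Section~\ref{sec:RPA} we obtain it by showing that the equation of motion of the density is approximately linear, as postulated in \cite{EC59}. The bounds proven up to that point would still allow $|\tilde\phi|\sim\kappa$ on a volume fraction $\alpha$, which would change $n_q$ at leading order. Such regions are excluded in Section~\ref{sec:rare}. In Section~\ref{sec:DV} we then solve \eqref{eq:eom} by letting the fermion and the density wave in $R_q\Psi$ propagate independently in imaginary time.

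\section{Basic Operator and Energy Estimates}\label{sec:energy}

Bounding a cubic operator by its anticommutator is a device used, for instance, in \cite{CHN24}. For $u=v$ and plane waves, the identity in the next proof is the second moment sum rule of \cite{VZN04}. We put $|u|_*:=\int_{|k|\le4}|\hat u|+(\int_{|k|>4}|\hat u|^2)^{1/2}$, so that $|v|_*\le C\alpha$.

\begin{lemma}[Anticommutator Bound]\label{lem:anti}
For bounded $f$ we have
\[
\{R_u(f),R_u(f)^*\}\le C\int|f|^2\big(|\phi_u|^2+|u|_*^2(1+\rho)\big)\;.
\]
In particular, if $|\hat u|\le\hat v$, then for all $q$, $p$, and all vectors $\Phi$,
\begin{align}
\|R_{u,q}^\sharp\Psi\|^2&\le C\int_k|\hat u|^2S+C|u|_*^2\;,\label{eq:Rq}\\
\|R_u(e^{ip\cdot x}f)^\sharp\Phi\|&\le C\|f\|_{H^2}\sup_z\|X_u(z)\Phi\|\;.\label{eq:Rf}
\end{align}
\end{lemma}

\begin{proof}
With $f_k:=e^{-ik\cdot x}f$, the canonical anticommutation relations (CAR) give
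\[
\{R_u(f),R_u(f)^*\}=\int|f|^2|\phi_u|^2-2\Re\int_k\hat u(k)R_u(f_k)^*a(f_k)-\int_k(\hat u*\overline{\hat u})(k)\,a^*(f_k)a(f_k)\;.
\]
Fix $\Phi$ with a definite particle number. Let $b^2:=\int|f|^2\ev{\Phi,(1+\rho)\Phi}$, and let $\beta^2<\infty$ be the supremum over $k$ of the expectation of $\{R_u(f_k),R_u(f_k)^*\}$ in $\Phi$. The function $k\mapsto\|a(f_k)\Phi\|$ is bounded by $b$ in both $L^2$ and $L^\infty$. By the inequalities of H\"older and Young,
\[
\beta^2\le\int|f|^2\|\phi_u\Phi\|^2+C|u|_*b\beta+C|u|_*^2b^2\;.
\]
This proves the first claim, and \eqref{eq:Rq} is the case of a plane wave. For \eqref{eq:Rf} we use the Sobolev inequality on unit balls.
\end{proof}

We also record the relations
\begin{equation}\label{eq:aR}
\{R_{u,q},a_p^*\}=L^{-3}\hat u(q-p)\rho_{q-p}-\int_k\hat u(k)a^*_{p-k}a_{q-k}\;,\qquad \{R_{u,q},a_p\}=\int_k\hat u(k)a_{p+k}a_{q-k}\;.
\end{equation}

\begin{lemma}[Moving Weights]\label{lem:shift}
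Let $A$ be a bounded operator of degree at most two in the fields. Let $F\ge0$ be a function of the positions that changes by at most $d$ when a particle is added. Then, for $n\ge1$,
\[
\|F^nA\Phi\|\le\|A\|\,\|(F+2d)^n\Phi\|\;,\qquad \|FA\Psi\|\le\|A\Psi\|^{1-1/n}\|A\|^{1/n}\|F+2d\|_{2n}\;.
\]
In particular, if $F+d\prec b$, $\|A\|\le\alpha^{-C}$, and $\|A\Psi\|\prec b'$ with $b'\ge\alpha^C$, then $\|FA\Psi\|\prec bb'$.
\end{lemma}

\begin{proof}
We have $1(F>t)A=1(F>t)\,A\,1(F+2d>t)$. Integration over $t$ gives the first bound, and H\"older's inequality gives the second.
\end{proof}

\begin{proposition}[Energy and Chemical Potential]\label{prop:energy}
We have
\begin{equation}\label{eq:energy}
\tau\prec\alpha^2\;,\qquad\int_qn_q\prec\alpha\;,\qquad\int_{|k|\ge\kappa/2}\hat v^2S\prec\alpha^2\;,\qquad\int_k\frac{\hat v(k)S(k)}{1+|k|^2}\le C\alpha\;.
\end{equation}
Moreover, with $l:=\log(1/\alpha)$ and $\epsilon_0:=\alpha l^3$, we have $K\ge-\epsilon_0|\cN-N|$ on Fock space.
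\end{proposition}

\begin{proof}
\step{Lower bound on the interaction} Consider any momentum eigenvector with density $k_1^3/3\pi^2$, where $k_1\le C$. In this step, $\ev\cdot$, $S$, $n_q$, and $\tau$ refer to that vector and to the ball $B_1:=\{|p|\le k_1\}$. Separating a thin shell around $|q|=k_1$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:bathtub}
\int_qn_q\le C(\alpha+\sqrt\tau)\;,\qquad\int_{|q|\le k_1+1}\sqrt{n_q}\le C(\alpha+\sqrt{l\tau})\;.
\end{equation}
Let $m_j:=2^{-j}$, and choose $J$ with $C_0\kappa\le m_J<2C_0\kappa$ for a large constant $C_0$. We decompose $v=u_0+\dots+u_{J+1}$ into functions of mean zero, where $\hat u_0+\dots+\hat u_j=\alpha/(|k|^2+m_j^2)$ for $j\le J$ and $k\ne0$. Let
\[
\mathrm{ex}[u]:=\int_{p\in B_1}\int_{q\in B_1}\hat u(p-q)\;,\qquad U_j:=\tfrac12\ev{\psi^*(0)\phi_{u_j}(0)\psi(0)}+\mathrm{ex}[u_j]\;,\qquad\beta_j:=\|\phi_{u_j}(0)\|_2+\alpha\;.
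\]

Let $j\le J$. We split $\psi=\psi_1+\psi_2+\psi_3$ according to $|p|\le k_1$, $k_1<|p|\le k_1+1$, and $|p|>k_1+1$. Since $u_j$ is a non-negative function minus its mean, $\phi_{u_j}\ge-C\alpha m_j^{-2}$. So the term with two factors $\psi_3$ is at least $-C\alpha m_j^{-2}\tau$. For $i\le2$ we have $\|[\psi_i(0),\phi_{u_j}(0)]\|\le\|\hat v*1_{B(0,k_1+1)}\|_2\le C\alpha$. So the terms with one factor $\psi_3$ are bounded by $C\beta_j\sqrt\tau$. The remaining terms that contain $\psi_2$ are bounded in momentum space, using \eqref{eq:Rq} and \eqref{eq:bathtub}. In the term with two factors $\psi_1$ we first anticommute $a_q^*$ to the right and then argue in the same way. By \eqref{eq:aR}, the anticommutator contributes at least $-\mathrm{ex}[u_j]$. Altogether,
\begin{equation}\label{eq:Uj}
U_j\ge-C\beta_j(\alpha+\sqrt{l\tau})-C\alpha m_j^{-2}\tau\;.
\end{equation}

For $j\ge1$ we also have $2U_j=\int_k\hat u_j(S-S_0)$. Here $S_0(k)\le C\min(|k|,1)$ is the structure factor of the free gas, so $\int_k\hat u_jS_0\le C\alpha m_j^2l$. This gives $U_{J+1}\ge-C\alpha^2l$. Since $\hat u_j\le\alpha m_j^{-2}$ for $j\le J$ and $\hat u_0^2\le C\alpha\hat u_1$, it also gives
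\begin{equation}\label{eq:betaj}
\beta_j^2\le C(U_j)_++C\alpha^2l\quad(1\le j\le J)\;,\qquad\beta_0^2\le C\alpha(U_1)_++C\alpha^2\;.
\end{equation}
We insert this into \eqref{eq:Uj} for those $j$ with $U_j<0$ and find $\sum_j(U_j)_-\le\frac18\tau+\frac14|U_1|+C\alpha^2l^4$. Hence
\begin{equation}\label{eq:Vlower}
L^{-3}\ev V+\mathrm{ex}[v]\ge\frac12\sum_j|U_j|-\frac\tau4-C\alpha^2l^4\;.
\end{equation}

\step{Proof of \eqref{eq:energy}} Comparing $\Psi$ with a Slater determinant of plane waves shows that $\tau+L^{-3}\ev V+\mathrm{ex}[v]\le\alpha^2$ for large $L$. Thus $\tau+\sum_j|U_j|\le C\alpha^2l^4$. The claims follow from \eqref{eq:bathtub}, \eqref{eq:betaj}, and $\hat v/(1+|k|^2)=\sum_{j\ge1}\hat u_j$.

\step{The chemical potential} Let $\mu:=1-\epsilon_0$. Suppose that the minimum of $E_{N'}-\mu N'$ over $N'\ge N$ is attained at some $N'>N$. By \eqref{eq:newton} and $\hat G_r\ge0$, we have $V\ge-C\alpha\cN(r^{-1}+r^2\cN/L^3)$ for $r\le1$. So the minimum exists and $N'\le CL^3$. We apply the first step to a ground state with $N'$ particles, for which $k_1\ge1$.

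The operator $K':=H-E_{N'}-\mu(\cN-N')$ is non-negative on the sectors with $N'\pm1$ particles. We sum $\ev{a_q^*K'a_q}\ge0$ over $|q|^2>\mu$ and $\ev{a_qK'a_q^*}\ge0$ over $|q|^2\le\mu$. By \eqref{eq:eom} and \eqref{eq:aR}, the result is
\[
\int_q(|q|^2-\mu)\big(\ev{a_q^*a_q}-1(|q|^2\le\mu)\big)+2L^{-3}\ev V+\int_{|q|^2\le\mu}\int_p\hat v(q-p)\ev{a_p^*a_p}\le0\;.
\]
Put $d:=|k_1-\sqrt\mu|$. The first term is at least $\tau+cd^2$, and the third is at least $2\,\mathrm{ex}[v]-C\alpha(d+\alpha+\sqrt\tau)$. By \eqref{eq:Vlower} we get $d\le C\alpha l^2$, which contradicts $d\ge\epsilon_0/2$. The same argument with $\mu:=1+\epsilon_0$ applies to $N'\le N$.
\end{proof}

\section{Screening of the Electric Potential}\label{sec:screening}

A \emph{bump of size} $r\ge1$ is a smooth function $\chi$, supported in a ball of radius $Cr$, with $|\nabla^n\chi|\le C_nr^{-3-n}$. Our estimates for bumps depend on finitely many of the $C_n$. A \emph{weight of size} $\ell$ is a probability density $w=\theta^2$ such that $\ell^{-3/2}\theta$ is a real bump. Every real bump is a linear combination of two weights, with bounded coefficients.

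\begin{lemma}[Local Energy Inequality]\label{lem:local}
Let $w=\theta^2$ be a weight of size $\ell\le1/\kappa$, and let $n:=\ell^{-3}N(\operatorname{supp}w)$. Let $\rho'\ge0$, and let $t(\rho')$ be the kinetic energy density of the free gas of density $\rho'$. Then, on the $N$-particle sector,
\begin{multline}\label{eq:local}
\int|\nabla(\theta\psi)|^2-\int w\rho-t(\rho')+\rho'+\int w\rho\tilde\phi-\rho'\int w\phi\\
\le CK+C(1+\rho')^2(\ell^{-2}+\epsilon_0)(1+n)+C\alpha n^2\;.
\end{multline}
For $w=w_1$ the last term can be omitted.
\end{lemma}

\begin{proof}
Let $s:=\sqrt\lambda\,\theta$ with a small constant $\lambda$, and let $\tilde s:=\sqrt{1-s^2}$. Let $\psi'$ be a second fermion field, in the gauge and translation invariant quasi-free state whose density matrix $\gamma'$ is the Fermi sea of density $\rho'$. Given an $N$-particle state for $\psi$, the field $\tilde s\psi+s\psi'$ satisfies the CAR and defines a new state on Fock space. We evaluate the inequality $K+\epsilon_0|\cN-N|\ge0$ in this state.

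The mean particle number changes by $\lambda(\rho'-\int w\rho)$. To bound $|\cN-N|$, put $A:=(1-s\gamma's)^{1/2}$. Then $A^{-1}\tilde s$ is a contraction, and the new state can be produced in two steps. First one mixes $A^{-1}\tilde s\psi$ with an empty reservoir, which only removes particles. Then one mixes $A\psi$ with a completely filled reservoir, which only adds particles, on average at most $\operatorname{tr}(1-A^2)=\lambda\rho'$. So the mean of $|\cN-N|$ is at most $\lambda(\rho'+\int w\rho)$.

By the IMS formula, the kinetic energy changes by
\[
-\lambda\int|\nabla(\theta\psi)|^2+\lambda t(\rho')+O\big(\ell^{-2}(n+\rho')\big)\;.
\]
We compute the interaction energy by Wick's rule for $\psi'$. The exchange terms are non-positive because $\hat v\ge0$ and $\gamma'\ge0$. So is the direct term $-\lambda^2\rho'\int w\rho\,(v*w)$. The interaction energy therefore changes by at most
\[
-\lambda\sum_{i\ne j}w(x_j)v(x_i-x_j)+\lambda\rho'\int w\phi+\frac{\lambda^2}2\sum_{i\ne j}w(x_i)w(x_j)v(x_i-x_j)+C\alpha\rho'^2\;.
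\]
By \eqref{eq:newton}, for each $j$ we have $\sum_{i\ne j}v(x_i-x_j)\ge\tilde\phi(x_j)-C\alpha+\sum_{i\ne j}\vs(x_i-x_j)$. For small $\lambda$, the terms with $\vs$ absorb the pairs with $|x_i-x_j|\le2$ in the third term. The other pairs contribute at most $C\alpha n^2$, and there are none if $w=w_1$.
\end{proof}

Bootstraps over scales and superharmonicity are familiar tools for classical Coulomb gases \cite{AS21,LRY19}. We use both in the next proof.

\begin{proposition}[Screening]\label{prop:screening}
For every bump $\chi$ of size $r$ we have
\[
\int\chi\phi\prec\kappa\;,\qquad\int\chi\,\delta\rho\prec\kappa+r^{-1}\;,\qquad\text{and moreover}\qquad\nabla\tilde\phi(x)\prec\alpha\;.
\]
\end{proposition}

\begin{proof}
Let $W$ be a smooth probability density and $F$ a non-decreasing $C^1$ function. Poisson's equation and translation invariance give
\begin{equation}\label{eq:sign}
\ev{F(W*\phi)\,W*\delta\rho}=\alpha^{-1}\ev{F'(W*\phi)\,|\nabla W*\phi|^2}\ge0\;.
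\end{equation}
To \emph{test} an operator inequality with a random variable $F$ means to take its expectation in $F\Psi$ and use \eqref{eq:IMS}.

\step{Bounds of order one} Let $\varphi:=\int w_1\phi$, $B:=B(0,5)$, and $\mathfrak m:=1+\sup_B\phi_-$. The numbers $A_p:=1+\|\varphi_-\|_p$ and $N_p:=1+\|N(B)\|_p$ are finite. With $W:=w_{20}*w_1$, \eqref{eq:newton} gives $\phi\ge w_1*W*\phi-C$, so $\mathfrak m^p\le C+C\int_{B(0,6)}(W*\phi)_-^p$. On $B(0,6)$ we have $W*\rho\ge cN(B)$. Hence \eqref{eq:sign} with $F(t)=-t_-^p$ and Jensen's inequality yield
\begin{equation}\label{eq:joint}
\ev{(1+N(B))\,\mathfrak m^p}\le C_pA_p^p\qquad\text{for }p>1\;.
\end{equation}
For $|x|\le1$ we have $G_1(x-\cdot)\ge cw_1$, so $\tilde\phi(x)\ge c\varphi_+-C\mathfrak m$. Thus \eqref{eq:local} implies
\begin{equation}\label{eq:crude}
\int|\nabla(\theta_1\psi)|^2+c\varphi_+\int w_1\rho-\rho'\varphi\le CK+CN(B)\mathfrak m+C_{\rho'}(1+N(B))\;.
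\end{equation}
Also $\Gamma(\varphi)\le C\alpha^2\sum_j(1+|x_j|)^{-4}$, so $\|\Gamma(\varphi)\|_p\le C\alpha^2N_p$. We test \eqref{eq:crude} three times, with real $m\ge2$.

First take $F=\varphi_-^m$ and $p=2m+1$. By \eqref{eq:joint}, the term $N(B)\mathfrak m$ is absorbed if $\rho'$ is a large constant depending on $p$. We get $A_p^p\le CA_p^{p-1}+CA_p^{p-3}N_{p/3}$, that is, $A_p\le C_pN_{p/3}^{1/3}$.

Next take $\rho'=0$. Let $\square$ be a small cube on which $\theta_1$ is constant and positive. Filling the Neumann eigenvalues of $\square$ shows that the first term of \eqref{eq:crude} is at least $cN(\square)^{5/3}-C$. We take $F=(\int\chi\rho)^m$, with a fixed non-zero bump $\chi\ge0$ supported in $\square$, and $p=2m+5/3$. Translation invariance, H\"older's inequality, and \eqref{eq:joint} give
\[
N_p^p\le CN_p^{2m+1}A_{3p/2}\le CN_p^{2m+4/3}\;.
\]
Hence $N_p$ and $A_p$ are bounded by constants, for every $p$.

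Finally take $\rho'=0$ and $F=\varphi_+^m$. By \eqref{eq:sign}, the left side is at least $c\bar\rho\ev{\varphi_+^{2m+1}}$. The right side has lower degree in $\varphi_+$, so $\|\varphi_+\|_p\le C_p$. We have thus shown the case $b=1$ of the statement
\begin{equation}\label{eq:hyp}
\int\chi\phi\prec b\;,\qquad\int\chi\,\delta\rho\prec b+r^{-1}\qquad\text{for all bumps of all sizes }r\;.
\end{equation}

\step{The bootstrap} Assume \eqref{eq:hyp} for a power $b\in[\kappa,1]$ of $\alpha$. We prove it for $b':=(\kappa b^2)^{1/3}$. By Newton's theorem, $(G_r-G_{2r})*\phi=\alpha r^2\chi*\delta\rho$ for a bump $\chi$ of size $r$. Summing over dyadic scales up to $1/\kappa$, we obtain
\begin{equation}\label{eq:grad}
r^n\nabla^{n+1}G_r*\phi\prec\kappa b\qquad\text{for }1\le r\le1/\kappa\;,\ n\ge0\;.
\end{equation}

Let $w$ be a weight of size $\ell\le1/b'$, where we may take $\ell$ to be dyadic. Write $\phi_w:=\int w\phi$ and $\delta\rho_w:=\int w\,\delta\rho$. Suppose that a random field $Y$ satisfies $r^n\nabla^nY\prec y$ near $\operatorname{supp}w$, for all $n$ and some $r\le\ell$. Then $\int wY\delta\rho\prec y(b+r^{-1})$. To see this, cut $w$ into bumps of size $r$ and expand $Y$ locally into a Fourier series. We apply this to the terms of
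\[
\tilde\phi-\phi_w=\sum_{r<\ell\text{ dyadic}}(G_r-G_{2r})*\phi+(G_\ell*\phi-\phi_w)\;,
\]
with $y=\alpha r^2(b+r^{-1})$ and $y=\kappa\ell b$, respectively. We get
\[
\int w(\tilde\phi-\phi_w)\,\delta\rho\prec\kappa\ell(b+\ell^{-1})^2\le C\ell^{-2}\;.
\]
Moreover $\int w(\tilde\phi-\phi)\prec\alpha$.

Let $\rho'=\bar\rho+\eta$, and let $|\eta|,|\eta'|\le c$. Since $\|a(\theta e^{ip\cdot x})\|\le1$, we have
\[
\int|\nabla(\theta\psi)|^2-(1+\eta')\int w\rho\ge-2\int_p(e_p-\eta')_-\;.
\]
So the first four terms of \eqref{eq:local} are at least $\eta'\delta\rho_w-C\eta^2-C\eta'^2$. Therefore
\begin{equation}\label{eq:boot}
(\eta'+\phi_w)\,\delta\rho_w-\eta\,\phi_w\le CK+C\eta^2+C\eta'^2+\mathcal E\;,
\end{equation}
with a random variable $\mathcal E\prec\ell^{-2}$. Note that $\Gamma(\phi_w)\prec\alpha^2\le\ell^{-4}$ and $\Gamma(\delta\rho_w)\prec\ell^{-5}$.

We test \eqref{eq:boot} with $F=(\pm\phi_w)_+^m$, choosing $\eta=\mp c/\ell$ and $\eta'=0$. The term $\phi_w\delta\rho_w$ can be dropped by \eqref{eq:sign}, and H\"older's inequality gives $\phi_w\prec1/\ell$. We then test it with $F=(\pm\delta\rho_w)_+^m$, choosing $\eta=0$ and $\eta'=\pm\alpha^{-\varepsilon}/\ell$. Now $|\phi_w|\le|\eta'|/2$ outside a negligible event, so $\|\delta\rho_w\|_p\le C\alpha^{-\varepsilon}/\ell$. If $\alpha^{-\varepsilon}/\ell>c$, this bound already follows from the first step.

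Hence both quantities in \eqref{eq:hyp} are $\prec1/r$ for $r\le1/b'$. Larger bumps are averages of bumps of size $1/b'$. For smaller bumps, \eqref{eq:grad} gives $\int\chi\phi\prec b'+\kappa b/b'\le2b'$. This proves \eqref{eq:hyp} for $b'$. For any $\varepsilon$, finitely many iterations lead to $b\le\alpha^{-\varepsilon}\kappa$. So \eqref{eq:hyp} and \eqref{eq:grad} hold with $b=\kappa$.
\end{proof}

We note some consequences. For $b\le\alpha^{1/10}$, the field $\phi_{\le b}$ is the convolution of $\tilde\phi$ with a rapidly decaying kernel of width $1/b$ and integral one. Together with \eqref{eq:energy} this gives
\begin{equation}\label{eq:split}
\phi_{\le b}\prec\kappa\;,\qquad\nabla\phi_{\le b}\prec\alpha\;,\qquad X_{>b}\prec\alpha/b\;,\qquad\text{and}\qquad\|X_{>b}\|_2\prec\alpha\ \text{ if }b\ge\kappa\;.
\end{equation}
Let $B$ be a ball of fixed radius. By \eqref{eq:crude}, every real random variable $F\prec1$ satisfies
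\begin{equation}\label{eq:kin}
\int_B\|\nabla\psi(x)F\Psi\|^2\di x\prec\|F\|_2^2+\ev{\Gamma(F)}\;,
\end{equation}
up to a negligible term. Taking for $F$ a smooth majorant of $N(B)^2$ and using Hardy's inequality in $B$, we obtain
\begin{equation}\label{eq:pair}
\Big\langle N(B)^2\sum_{i\ne j}\frac{1_B(x_i)1_B(x_j)}{|x_i-x_j|^2}\Big\rangle\prec1\;.
\end{equation}

\section{Controlling the Density Fluctuations}

For a symbol $f(k,p)$ and a family of operators $A=(A_k)$ we write
\[
\rho_k(f):=\sum_pf(k,p)\big(a^*_{p-k}a_p-\delta_{k,0}1_{\BF}(p)\big)\;,\qquad\tn A_b^2:=\int_{|k|\le b}L^{-3}\|A_k\Psi\|^2\;.
\]
With $A(x):=\int_ke^{ik\cdot x}A_k$ and $w:=w_{1/b}$, \eqref{eq:planch} gives $\tn A_b\le C\|\int w(x)A(x)\Psi\di x\|$. If $d=g(-i\nabla)\psi^\sharp$ with $|g|\le1$, then the CAR and the Cauchy--Schwarz inequality give, for any vectors $\Theta(x)$,
\begin{equation}\label{eq:ortho}
\Big\|\int w(x)d^*(x)\Theta(x)\di x\Big\|^2\le Cb^3\sup_x\|\Theta(x)\|^2+\iint w(x)w(y)\|d(y)\Theta(x)\|^2\di x\di y\;.
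\end{equation}

\begin{lemma}[One-Body Fluctuations]\label{lem:fluct}
Let $\kappa\le b\le1/10$.
\begin{enumerate}
\item[(a)] If $g$ depends only on $p$ and $|g|\le1$, then $\tn{\rho(g)^\sharp}_b\prec(1+\|g\|_2)b^2$.
\item[(b)] If $4\le\Lambda\le1/\alpha$, then $\tn{\rho(1-\zeta(p/\Lambda))}_b\prec\alpha/\Lambda$.
\item[(c)] Let $f$ vanish for $|p|>1/\alpha$. Tile $\mathbb R^3$ by cubes $\sigma$ of side $\vartheta\in[b,1]$, and put
\[
f_\sigma(k):=\sum_{|\beta|\le4}\vartheta^{|\beta|}\sup_{p\in2\sigma}|\partial_p^\beta f(k,p)|\;,\qquad W_\sigma:=\frac{\vartheta^3}{\vartheta+\min_{p\in3\sigma}|e_p|}+\frac{b^3}\alpha\;.
\]
Then
\[
\tn{\rho(f)}_b^2\prec\int_{|k|\le b}\int_{p\in\BF,\ p-k\notin\BF}|f(k,p)|^2+\alpha^2\sup_k\sum_\sigma W_\sigma f_\sigma(k)^2\;.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_k^*$ be the part of $\rho_k(f)$ with $p\in\BF$ and $p-k\notin\BF$. The commutator $[A_k,A_k^*]$ is bounded by the sum of $|f|^2$ over these $p$. So, at the cost of the first term in (c), we may replace $A_k^*$ by $A_k$. After that, every term ends with an annihilation of an excitation.

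Consider first a symbol $|g|\le1_\sigma$ that depends only on one of the two momenta $p$ and $p-k$. Both momenta then lie in $3\sigma$. On each side of the Fermi surface, we split $3\sigma$ into $O(l)$ dyadic shells $|e_p|\sim E$, the innermost being $|e_p|\le E=\alpha$. Let
\[
\tau_\sigma:=\int_{p\in3\sigma}\big(|e_p|n_p+\alpha1(|e_p|\le\alpha)\big)\;,\qquad\text{so that}\qquad\sum_\sigma\tau_\sigma\prec\alpha^2\;.
\]
An excitation field in the shell $E$ satisfies $\|c\|^2\le C\vartheta^2\min(\vartheta,E)$ and $\|c\Psi\|^2\le C\tau_\sigma/E$. We have to bound terms of the form $c_1^\sharp(x)c_2(x)$. In $\|c_1(y)c_2(x)\Psi\|$ the two fields anticommute, so we may use the operator norm for the one with smaller $E$. With \eqref{eq:ortho} we get the bound $CW_\sigma\tau_\sigma$ for the square of each term.

For (c), we expand $f(k,\cdot)$ on each cube into a Fourier series, whose $n$-th coefficient is at most $C(1+|n|)^{-4}f_\sigma(k)$. The claim follows from the Cauchy--Schwarz inequality in $\sigma$ with weights $W_\sigma$.

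For (a), we use the above with $\vartheta=1$ on $|p|\le2$. By \eqref{eq:ortho}, the momenta $|p|>2$ contribute at most $C(b^3+\|g\|_2^2)\tau$ to the square.

For (b), put $\psi_>:=(1-\zeta(-i\nabla/\Lambda))\psi$ and $n:=\int w\rho\prec1$. By \eqref{eq:ortho}, the square is at most $C\int w(x)\|(1+n)^{1/2}\psi_>(x)\Psi\|^2\di x$. The event $n\le\alpha^{-\varepsilon}$ contributes at most $C\alpha^{-\varepsilon}\tau/\Lambda^2$. Its complement is negligible, because $\psi_>$ differs from $\psi$ by a bounded field, to which Lemma~\ref{lem:shift} applies.
\end{proof}

The next lemma rests on the third moment sum rule of Puff \cite{Puf65}.

\begin{lemma}[Bound on the Current]\label{lem:m2}
For $0<|k|\le\kappa$ we have $L^{-3}\|K\rho_k\Psi\|^2\prec\kappa|k|^2$.
\end{lemma}

\begin{proof}
Let $m_n:=L^{-3}\sum_\pm\|K^{n/2}\rho_{\pm k}\Psi\|^2$. By \eqref{eq:IMS}, $m_1=2\bar\rho|k|^2$. Since $m_2^2\le m_1m_3$, it suffices to show that $m_3\prec\alpha|k|^2$.

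Let $\hat k:=k/|k|$. For $\xi=\hat k\cos(k\cdot x)$ and $\xi=\hat k\sin(k\cdot x)$, put $D_\xi:=\sum_j(\xi\cdot\nabla+\frac12\operatorname{div}\xi)_j$. The commutators of $H$ with $\sum_j\cos(k\cdot x_j)$ and $\sum_j\sin(k\cdot x_j)$ are the operators $\pm2|k|D_\xi$. Since $\Psi\in H^2$, it follows that
\[
m_3=\frac{8|k|^2}{L^3}\sum_\xi\ev{D_\xi\Psi,KD_\xi\Psi}=\frac{4|k|^2}{L^3}\sum_\xi\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{t=0}\ev{e^{tD_\xi}\Psi,He^{tD_\xi}\Psi}\;.
\]
We compute the derivative by changing variables along the flow of $\xi$. The kinetic energy contributes at most $C|k|^2L^3\le C\alpha L^3$. Since $\sum_\xi\xi\cdot\nabla\xi=0$, the interaction contributes
\[
\Big\langle\sum_{i<j}|e^{ik\cdot x_i}-e^{ik\cdot x_j}|^2\,\big((\hat k\cdot\nabla)^2v\big)(x_i-x_j)\Big\rangle\;.
\]
The part due to $\vs$ is $\prec\alpha|k|^2L^3$ by \eqref{eq:pair}. The part due to $G_1*v$ is a pair potential with Fourier coefficients $\alpha(s(p+k)+s(p-k)-2s(p))$, where $s(p):=(\hat k\cdot p)^2|p|^{-2}\hat G_1(p)$ and $s(0):=0$. The coefficient at $p=0$ is at most $2\alpha$. The others are bounded by $C|k|^2\hat v(p)(1+|p|^2)^{-1}$. By \eqref{eq:energy}, this part is at most $C\alpha L^3$.
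\end{proof}

\section{Proof of Theorem~\ref{thm:fermi}}\label{sec:fermi}

\begin{proposition}[Variance of the Potential]\label{prop:variance}
We have $\|\phi(0)\|_2^2=\int_k\hat v^2S\prec\alpha^2$.
\end{proposition}

\begin{proof}
By \eqref{eq:energy}, it suffices to bound $y^2:=\int_k\zeta(k/\kappa)\hat v^2S$. Let
\[
\hat u(k):=\zeta(k/\kappa)\hat v(k)|k|^{-2}\;,\qquad\xi:=\nabla\phi_u\;,\qquad Y:=\nabla\xi(0)\;.
\]
By the Sobolev inequality, $\|\sup_B|\nabla\xi|\,\|_2\le Cy$ for balls $B$ of fixed radius. The entries of $Y$ satisfy $\ev{\Gamma(Y)}\le C\alpha^2$. They are also $\prec1$, by Mikhlin's multiplier theorem applied to $\tilde\phi$.

For smooth $f$ we have, as a form on $H^2$,
\[
\Big[H,\Big[H,\int f\rho\Big]\Big]=-4\int\nabla^2f:\mathsf T+\int\rho\,\Delta^2f+2\sum_{i<j}\big(\nabla f(x_i)-\nabla f(x_j)\big)\cdot\nabla v(x_i-x_j)\;,
\]
where $\mathsf T:=\nabla\psi^*\otimes\nabla\psi$. We take $f=e^{-ik\cdot x}$, evaluate between $\rho_k\Psi$ and $\Psi$, and sum with the weight $\hat u(k)$. The term with $\Delta^2f$ is non-negative. By Lemma~\ref{lem:m2},
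\begin{equation}\label{eq:force}
\frac2{L^3}\Big\langle\sum_{i<j}(\xi(x_i)-\xi(x_j))\cdot\nabla v(x_i-x_j)\Big\rangle-4\ev{Y:\mathsf T(0)}\le\int_k\hat u(k)\frac{\|K\rho_k\Psi\|^2}{L^3}\prec\alpha^2\;.
\end{equation}

\step{The interaction term} By \eqref{eq:pair}, the contribution of $\vs$ to \eqref{eq:force} is $\prec\alpha y$. With $\phi':=w_2*\phi$ and Poisson's equation, the contribution of $G_1*v$ to the sum is
\begin{align*}
\int\rho\,\xi\cdot\nabla\tilde\phi&=\bar\rho\int\xi\cdot\nabla\tilde\phi+\frac1\alpha\int\nabla\xi:\Big(\nabla\phi'\otimes\nabla\phi'-\frac12|\nabla\phi'|^2\Big)\\
&\quad+\iint\delta\rho(x)\,w_2(x-x')\,\big(\xi(x)-\xi(x')\big)\cdot\nabla\phi'(x')\di x\di x'\;.
\end{align*}
Per unit volume, the first term has expectation $\bar\rho\int_k\zeta(k/\kappa)\hat G_1\hat v^2S\ge cy^2$. Since $\phi'-\tilde\phi=\alpha\chi*\delta\rho$ for a bump $\chi$ of size one, Proposition~\ref{prop:screening} gives $\nabla\phi'\prec\alpha$. So the other two terms contribute $\prec\alpha y$.

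\step{The kinetic term} Only the modes $0<|k|\le\kappa$ of $\mathsf T$ contribute. Let $\mathsf T_>$ be defined like $\mathsf T$, with $\psi$ replaced by $\psi_>:=(1-\zeta(-i\nabla/4))\psi$. The relevant modes of $\mathsf T-\mathsf T_>$ have a smooth symbol supported in $|p|\le5$. By Lemma~\ref{lem:fluct}(c) with $\vartheta=1$, they contribute $\prec\alpha y$.

We may convolve $\mathsf T_>$ with the kernel of $\zeta(-i\nabla)$ without changing its contribution. We then use the Cauchy--Schwarz inequality and $\|\nabla\psi_>(x)\Psi\|^2\le C\tau$. Since $\psi-\psi_>$ is the convolution of $\psi$ with a rapidly decaying kernel, \eqref{eq:kin} bounds this contribution by
\[
C\sqrt\tau\,\sup_z\Big(\int_{B(z,1)}\|\nabla\psi(x)Y\Psi\|^2\di x\Big)^{1/2}\prec\alpha(y+\alpha)\;.
\]
Thus \eqref{eq:force} gives $y^2\prec\alpha y+\alpha^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fermi}]
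For $|e_q|\le2\epsilon_0$ the claim follows from $n_q\le1$. Otherwise, \eqref{eq:eom} and Proposition~\ref{prop:energy} give $\sqrt{n_q}\le2|e_q|^{-1}\|R_q^\sharp\Psi\|$. By \eqref{eq:Rq} and Proposition~\ref{prop:variance}, $\|R_q^\sharp\Psi\|\prec\alpha$ uniformly in $q$.
\end{proof}

\section{Justification of the Random Phase Approximation}\label{sec:RPA}

In this section $P:=\alpha^{-\gamma}$ with a small constant $\gamma>0$, and $b:=\kappa P$. Exponents $C$ in $P^C$ do not depend on $\gamma$. We call a symbol \emph{admissible} if it is supported in $0<|k|\le b$, $|p|\le P^C$ and satisfies $|\partial_p^\beta f|\le P^{C_\beta}$.

\begin{lemma}[Linearization]\label{lem:linear}
For admissible $f$ we have
\[
[V,\rho_k(f)]=2\hat v(k)\rho_k\int_{p\in\BF}\big(f(k,p)-f(k,p+k)\big)+Z_k\;,\qquad\tn Z_b\le P^C\alpha^{19/12}\;.
\]
\end{lemma}

\begin{proof}
Let $b_1:=\alpha^{1/3}$. We split $V=V_1+V_2$ according to $\hat v_1:=\zeta(\cdot/b_1)\hat v$ and $v_2:=v-v_1$. Note that $\hat v_2(k)=0$ for $|k|\le b$. Bounded functions of $k$ can be taken out of $\tn\cdot_b$. Hence, by a Fourier expansion in $p$, any estimate of an expression linear in $f$ reduces to smooth symbols $g=g(p)$ with $|g|\le1$, at the cost of a factor $P^C$.

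\step{The long-range part} By the CAR,
\[
[V_1,\rho_k(g)]=\int_{k'}\hat v_1(k')\rho_{k'}\sum_p\big(g(p)-g(p+k')\big)a^*_{p-k+k'}a_p-\rho_k(g_1)\;,
\]
where $g_1:=\int_{k'}\hat v_1(k')(g-g(\cdot+k'))=O(\alpha)$. By Lemma~\ref{lem:fluct}(a), the last term contributes at most $P^C\alpha^2$. Replacing $a^*_{p-k+k'}a_p$ by $\delta_{k,k'}1_{\BF}(p)$ gives the main term of the lemma.

Write $g(p)=\int_{\mathbb R^3}\check g(y)e^{ip\cdot y}\di y$, and let $\tilde g$ be a cutoff equal to one within distance one of $\operatorname{supp}g$. The remainder is the $k$-th mode of
\[
\int\check g(y)\big(\phi_{\le b_1}(x)-\phi_{\le b_1}(x+y)\big)W_y(x)\di y\;,\qquad W_y(x):=\int_{k'}\zeta\Big(\frac{k'}{4b_1}\Big)e^{ik'\cdot x}\rho_{k'}(\tilde ge^{ip\cdot y})\;.
\]
We have $\|W_y(x)\|\le P^C$, and $\|W_y(x)\Psi\|\le P^Cb_1^2$ by Lemma~\ref{lem:fluct}(a). The difference of the potentials is $\prec\alpha|y|$ by \eqref{eq:split}, and it changes by at most $C\alpha|y|$ when a particle is added. Lemma~\ref{lem:shift} gives the bound $P^C\alpha^{5/3}$.

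\step{The short-range part} In this step $R$ stands for $R_{v_2}$. We have
\[
[V_2,\rho_k(f)]=A_k(f)-A_{-k}(f^\dagger)^*\;,\qquad A_k(f):=\sum_pf(k,p)R^*_{p-k}a_p\;,
\]
where $f^\dagger(-k,p-k):=\overline{f(k,p)}$ is admissible. So it suffices to bound $\tn{A(g)^\sharp}_b$. By \eqref{eq:aR}, for $0<|k|\le b$,
\[
A_k(g)=\sum_{p\notin\BF}g(p)R^*_{p-k}a_p-\sum_{p\in\BF}g(p)a_pR^*_{p-k}-\rho_k\big(\hat v_2*(g1_{\BF})\big)\;.
\]
The last symbol is $O(\alpha)$ in $L^2\cap L^\infty$, so it contributes at most $P^C\alpha^2$.

We split the two sums into dyadic shells $|e_p|\sim E$, the innermost being $|e_p|\le E=\alpha^{2/3}$. Then $p-k$ can be restricted to a set of measure at most $P^C(E+\kappa)$ that does not depend on $k$. Let $R(x)$ be the field $\phi_{v_2}\psi$ restricted to this set of momenta. In position space we obtain terms $R^\sharp(x)c(x)$ and $c^*(x)R^\sharp(x)$, with an excitation field $c$ in the shell. Lemma~\ref{lem:shift} and \eqref{eq:split} give $\|X_{>b_1}(z)c(y)\Psi\|\prec\alpha^{5/3}E^{-1/2}$; here we use $n=1$ for the innermost shell and large $n$ for the others. By \eqref{eq:Rf},
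\begin{equation}\label{eq:Rc}
\|R^\sharp(x)c(y)\Psi\|\le P^C\alpha^{5/3}(1+\kappa/E)^{1/2}\le P^C\alpha^{19/12}\;,\qquad\|R^\sharp(x)\Psi\|\le P^C\alpha\;.
\end{equation}
This bounds the terms of the first kind.

For the terms of the second kind we use \eqref{eq:ortho}, anticommute $c(y)$ with $R^\sharp(x)$, and apply \eqref{eq:Rc}. Only the anticommutators $B_{pq}:=\{R_q,a_p\}$ and their adjoints occur. By $w\le Cb^3$, translation invariance, and Plancherel's identity, their contribution to the square is at most
\[
Cb^3L^{-3}\sum_{|p|,|q|\le P^C}\|B_{pq}^\sharp\Psi\|^2\;.
\]
By \eqref{eq:aR} we have $[B_{pq},B_{pq}^*]\le CL^{-3}\int_k\hat v_2^2\le CL^{-3}\alpha^2/b_1$. Since $|v_2(x)|\le C\alpha|x|^{-1}(1+b_1|x|)^{-4}$, \eqref{eq:pair} gives
\[
\sum_{p,q}\|B_{pq}\Psi\|^2\le\Big\langle\sum_{i\ne j}v_2(x_i-x_j)^2\Big\rangle\prec L^3\alpha^2/b_1\;.
\]
So this contribution is at most $P^Cb^3\alpha^2/b_1\le P^C\alpha^{19/6}$.
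\end{proof}

Let $\mu_k$ be the spectral measure of $K$ in the vector $L^{-3/2}\rho_k\Psi$. It is supported in $[0,\infty)$ and has mass $S(k)$. For $\lambda>0$ we define
\begin{equation}\label{eq:Pi}
\Pi(k,\nu):=\int_{p\in\BF}\frac{4(e_{p+k}-e_p)}{(e_{p+k}-e_p)^2+\nu^2}\;,\qquad I(k,\lambda):=\frac1{2\pi}\int_{\mathbb R}\frac{\Pi(k,\nu)}{1+\hat v(k)\Pi(k,\nu)}\,\frac{\di\nu}{(\lambda+i\nu)^2}\;.
\end{equation}
The terms with $p+k\in\BF$ cancel, so the Lindhard function $\Pi$ is non-negative. For $L\to\infty$ and $|k|\le1$,
\begin{align}
\Pi(k,2|k|\mu)&=\frac1{4\pi^2|k|}\int_0^\infty\Big[\big(1-(t-\tfrac{|k|}2)^2\big)_+-\big(1-(t+\tfrac{|k|}2)^2\big)_+\Big]\frac{t\di t}{t^2+\mu^2}\nonumber\\
&=\frac{Q(\mu)}{2\pi^2}\big(1+O(|k|)\big)\;,\label{eq:lindhard}
\end{align}
because the bracket equals $2t|k|$ for $t\le1-|k|/2$. In this limit $\Pi\le C$ for all $k$ and $\nu$.

\begin{proposition}[Spectral Measure of the Density]\label{prop:RPA}
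Let $\gamma$ be small enough, let $\cK:=\{\kappa/P\le|k|\le\kappa P\}$, and let $\nu_0:=\kappa P^{-24}$. Then, for any choice of $\lambda_k\in[\kappa/P,1]$,
\begin{align}
\int_{k\in\cK}\int\frac{\nu_0^2}{\omega^2+\nu_0^2}\,\mu_k(\mathrm d\omega)&\prec\alpha^2P^{-20}\;,\label{eq:static}\\
\int_{k\in\cK}\lambda_k^2\,\bigg|\int\frac{\mu_k(\mathrm d\omega)}{(\omega+\lambda_k)^2}-I(k,\lambda_k)\bigg|&\prec\alpha^2P^{-8}\;.\label{eq:RPA}
\end{align}
\end{proposition}

\begin{proof}
For $|\nu|\ge\nu_0$, let
\[
f_\nu(k,p):=1_\cK(k)\,\frac{\zeta\big((p-k/2)P^{-10}\big)}{e_{p-k}-e_p-i\nu}\;.
\]
Then $\nu f_\nu$ is admissible and $\rho_k(f_\nu)^*=-\rho_{-k}(f_\nu)$. The numerator differs from $\zeta(pP^{-10})$ by $b$ times an admissible symbol. So Lemmas~\ref{lem:linear} and~\ref{lem:fluct} give, for $k\in\cK$,
\begin{equation}\label{eq:resp}
(K-i\nu)\rho_k(f_\nu)\Psi=(1+\hat v\Pi)\rho_k\Psi+Z_k'\Psi\;,\qquad\tn{Z'}_b\prec\alpha P^{-10}+P^C\alpha^{13/12}\prec\alpha P^{-10}\;.
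\end{equation}

\step{Low frequencies} This is a velocity averaging argument in the spirit of \cite{GLPS88}. Since $1+\hat v\Pi\ge1$, the left side of \eqref{eq:static} is at most $2\tn{\rho(\nu_0f_{\nu_0})}_b^2+2\tn{Z'}_b^2$. We apply Lemma~\ref{lem:fluct}(c) with $\vartheta=\nu_0/b$. For $p\in\sigma$ we have $f_\sigma(k)\le C(1+|e_{p-k}-e_p|/\nu_0)^{-1}$. In the first term of (c) we have $|e_p|\le|e_{p-k}-e_p|$, so this term is at most $Cb^3\nu_0=C\alpha^2P^{-21}$. In the second term we integrate first over planes orthogonal to $k$ and obtain
\[
\sum_\sigma W_\sigma f_\sigma(k)^2\le C\int_{|p|\le2P^{10}}\frac{\di p}{(\vartheta+|e_p|)(1+|e_{p-k}-e_p|/\nu_0)^2}+P^C\kappa\prec\frac{\nu_0}{|k|}+P^C\kappa\prec P^{-23}\;.
\]
This proves \eqref{eq:static}.

\step{The response function} By the CAR and \eqref{eq:energy},
\[
L^{-3}\ev{[\rho_k^*,\rho_k(f_\nu)]}-\Pi(k,\nu)\prec\alpha/|\nu|\;.
\]
On the other hand, the expectation of the commutator equals $\ev{\rho_k\Psi,\rho_k(f_\nu)\Psi}+\ev{\rho_{-k}(f_\nu)\Psi,\rho_{-k}\Psi}$. We insert \eqref{eq:resp} and use $\int_{k\in\cK}S\prec\alpha^2P^4$, which follows from Lemma~\ref{lem:fluct}(a) and (b). This gives
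\begin{equation}\label{eq:green}
\int_{k\in\cK}\bigg|\int\frac{\mu_k(\mathrm d\omega)}{\omega-i\nu}+\int\frac{\mu_{-k}(\mathrm d\omega)}{\omega+i\nu}-\frac\Pi{1+\hat v\Pi}\bigg|\prec\frac{\alpha^2P^{-8}}{|\nu|}\;.
\end{equation}

For $\omega>0$, the integral of $(2\pi)^{-1}(\lambda+i\nu)^{-2}(\omega\mp i\nu)^{-1}$ over $\nu\in\mathbb R$ equals $(\omega+\lambda)^{-2}$ for the upper sign and zero for the lower sign. Restricting it to $|\nu|\ge\nu_0$ causes an error of at most $C\lambda^{-2}\min(1,\nu_0/\omega)$. By continuity, this bound holds also for $\omega=0$. We multiply the expression in \eqref{eq:green} by $(2\pi)^{-1}\lambda_k^2(\lambda_k+i\nu)^{-2}$ and integrate over $|\nu|\ge\nu_0$, which costs a logarithm. By \eqref{eq:static} and the Cauchy--Schwarz inequality, the errors due to the restriction are $\prec\alpha P^2\cdot\alpha P^{-10}$. The range $|\nu|<\nu_0$ in $I$ contributes at most $Cb^3\nu_0$. This proves \eqref{eq:RPA}.
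\end{proof}

\section{Excluding Rare Regions}\label{sec:rare}

We now fix $\gamma$ as in Proposition~\ref{prop:RPA} and put $c_0:=\gamma/10$. Interpolation between $X\prec\kappa$ and $\|X\|_2\prec\alpha$ gives $\|X\|_4\prec\alpha^{3/4}$. We need to improve this exponent.

\begin{proposition}[Fourth Moment]\label{prop:four}
We have $\|X(z)\|_4\prec\alpha^{3/4+c_0}$.
\end{proposition}

\begin{proof}
By \eqref{eq:split} and interpolation, $\|X_{>\kappa P}\|_4^4\prec\alpha^3P^{-2}$. Let $b_0:=2\kappa/P$.

\step{Intermediate momenta} Let $F:=\phi_{\le\kappa P}(0)-\phi_{\le b_0}(0)$ and $F_1:=\operatorname{sgn}(F)(|F|-\alpha^{3/4})_+$. We have $F\prec\kappa$, $\|F\|_2\prec\alpha$, and $\Gamma(F)\prec\alpha^2\kappa P$. The event $F_1\ne0$ has probability $\prec\alpha^{1/2}$, so $\ev{\Gamma(F_1)}\prec\alpha^{5/2}\kappa P$. We split the spectrum of $K$ at $\nu_0$ and use \eqref{eq:IMS}, \eqref{eq:static}, and $\hat v\le P^2$ on $\cK$:
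\[
\|F_1\|_2^2\le\ev{F_1F}\le\|F_1\|_2\,\|1(K\le\nu_0)F\Psi\|+\nu_0^{-1/2}\ev{\Gamma(F_1)}^{1/2}\|F\|_2\prec\alpha^2P^{-8}+\alpha^{9/4}P^{13}\;.
\]
Hence $\|F\|_4^4\prec\alpha\|F_1\|_2^2+\alpha^{7/2}\prec\alpha^3P^{-8}$. So $X':=X_{>b_0}$ satisfies $\|X'\|_4^4\prec\alpha^3P^{-2}$.

\step{Small momenta} Let $Y:=\phi_{\le b_0}(0)$. A large value of $Y$ would shift the local Fermi surface and so violate local neutrality. To make this precise, let $\kappa P^{-1/3}\le\eta\le\alpha^{1/4}$. Put $\Phi:=j(Y/\eta)\Psi$, where $0\le j\le1$ is smooth, zero below $1$, and one above $2$. Lemma~\ref{lem:m2} gives $\|KY\Psi\|^2\prec\alpha^3/P$. Since $K\Phi=\eta^{-1}j'KY\Psi-\eta^{-2}j''\Gamma(Y)\Psi$ and $\Gamma(Y)\prec\alpha^2\kappa$, we have
\begin{equation}\label{eq:KPhi}
\|K\Phi\|^2\prec\alpha^3P^{-1}\eta^{-2}\;,\qquad\|X'(z)\Phi\|^2\prec\alpha^{3/2}P^{-1}\|\Phi\|\;.
\end{equation}

Let $\ell:=\sqrt P/\kappa$, $\theta:=\sqrt{w_\ell}$, and $f_p:=\theta e^{ip\cdot x}$. By \eqref{eq:eom},
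\[
(K+e_p+Y)a(f_p)\Phi=a(f_p)K\Phi-R_{>b_0}(f_p)\Phi-\int\bar f_p\,(\phi_{\le b_0}-Y)\psi\,\Phi-a((h-e_p)f_p)\Phi\;.
\]
In the third term we expand $\phi_{\le b_0}$ into its Taylor series at the origin. Bernstein's inequality gives $\|\partial^\beta\phi_{\le b_0}(0)\|_n\le(Cb_0)^{|\beta|}\|Y\|_n$. So, by Lemma~\ref{lem:shift}, this term has norm $\prec\kappa b_0\ell\|\Phi\|=2\|\Phi\|/\ell$. Together with \eqref{eq:Rf}, the first three terms are bounded by some $\epsilon$, independent of $p$, with
\[
\epsilon\prec\|K\Phi\|+\sup_z\|X'(z)\Phi\|+\|\Phi\|/\ell\;.
\]
Let $\epsilon_p$ be the norm of the last term. For $|p|\le2$ we have $\epsilon_p\le C\|\Phi\|/\ell$. By Plancherel's identity,
\[
\int_{|p|>2}\frac{\epsilon_p^2}{|p|^2}\le C\Big\langle\Phi,\int(|\nabla\theta|^2+|\Delta\theta|^2)\rho\;\Phi\Big\rangle\prec\|\Phi\|^2/\ell^2\;.
\]

On the support of $a(f_p)\Phi$ we have $Y\ge\eta-C\alpha$, and on its sector $K\ge-\epsilon_0$. Hence $\|a(f_p)\Phi\|\le(\epsilon+\epsilon_p)/(e_p+\eta/2)$ for $e_p\ge-\eta/4$. For the other $p$ we use $\|a(f_p)\|\le1$. Summing the squares over $p$ and the spin, we find
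\[
\Big\langle\Phi,\int w_\ell\,\delta\rho\;\Phi\Big\rangle\le-c\eta\|\Phi\|^2+C\eta^{-1}\big(\epsilon^2+\|\Phi\|^2/\ell^2\big)\;.
\]
But Proposition~\ref{prop:screening} gives $\int w_\ell\,\delta\rho=-\alpha^{-1}\int\phi\,\Delta w_\ell\prec\kappa/P$. Both $\kappa/P$ and $1/\ell$ are smaller than $\eta$ by a power of $\alpha$. Therefore $\eta^2\|\Phi\|^2\prec\|K\Phi\|^2+\sup_z\|X'(z)\Phi\|^2$, and \eqref{eq:KPhi} yields
\[
\eta^4\,\mathbb P(Y\ge2\eta)\prec\alpha^3P^{-1}\;.
\]
The same argument with $(K-e_p-Y)a^*(f_p)\Phi$ for $e_p\le\eta/4$ bounds $\mathbb P(Y\le-2\eta)$. We sum over dyadic $\eta$. Values $|Y|\le2\kappa P^{-1/3}$ are controlled by $\|Y\|_2\prec\alpha$, and values above $\alpha^{1/4}$ are negligible. This gives $\|Y\|_4^4\prec\alpha^3P^{-2/3}$ and completes the proof.
\end{proof}

The second bound of the next lemma uses Davies' method of weighted semigroup estimates \cite{Dav89}.

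\begin{lemma}[Products of Fluctuations]\label{lem:products}
Let $b\le1$. If $c$ is an excitation field with momenta $|p|\le\Lambda$, where $1\le\Lambda\le1/\alpha$, then
\begin{equation}\label{eq:Xc}
\|X(z)c(x)\Psi\|+\|\phi_{\le b}(z)c(x)\Psi\|\prec\Lambda\,\alpha^{5/4+c_0}\;.
\end{equation}
Moreover, for $0\le t\le\alpha^{-3/5}$,
\begin{equation}\label{eq:Xphi}
\|X(z)e^{-tK}\phi(x)\Psi\|+\|X(z)e^{-tK}\phi_{\le b}(x)\Psi\|\prec\alpha^{3/2+c_0}\;.
\end{equation}
\end{lemma}

\begin{proof}
The field $\phi_{\le b}$ is the convolution of $\phi$ with an integrable kernel that is smooth on the unit scale, so $\|\phi_{\le b}\|_4\le C\|X\|_4$. We split $c$ into dyadic shells, the innermost being $|e_p|\le\alpha$. Each piece satisfies $\|c\|\,\|c\Psi\|\prec\Lambda\alpha$. So \eqref{eq:Xc} follows from Lemma~\ref{lem:shift} with $n=2$.

It suffices to prove \eqref{eq:Xphi} for $\phi$. Let $r:=\alpha^{-1/10}$, $n:=\sum_j(1+|x_j-z|/r)^{-4}$, and
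\[
F:=\Big(\int_{B(z,1)}|G_r*\phi|^2\Big)^{1/2}+\alpha^{3/5}+\alpha n\;.
\]
By \eqref{eq:newton}, $X(z)\le CF$. For every configuration, $\Gamma(F)\le C\alpha^2r^{-2}n\le C\alpha^{3/5}F^2$. With $\xi_t:=e^{-tK}\phi(x)\Psi$, we therefore have
\[
\frac{\mathrm d}{\mathrm dt}\|F\xi_t\|^2=-2\ev{F\xi_t,KF\xi_t}+2\ev{\xi_t,\Gamma(F)\xi_t}\le C\alpha^{3/5}\|F\xi_t\|^2\;.
\]
It remains to bound $\|F\phi(x)\|_2$. We average over translations by at most one, which replaces $|\phi(x)|$ by $CX(x)$. Since $\alpha n\prec\alpha^{7/10}$, we get $\|F\phi(x)\|_2\prec\|X\|_4^2+\alpha^{3/5}\|X\|_2\prec\alpha^{3/2+c_0}$.
\end{proof}

\section{Conclusion of the Proof of Theorem~\ref{thm:DV} and Corollary~\ref{cor:Z}}\label{sec:DV}

\begin{proof}[Proof of Theorem~\ref{thm:DV}]
We choose $\delta$ to be a sufficiently small multiple of $c_0$ and set
\[
T:=M^2/\kappa\;,\qquad E:=\kappa M^7\;,\qquad b:=\kappa M^{17}\;,\qquad\Lambda:=M^{10}\;.
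\]
By polarization we may assume that $f=m^2$. Here $m$ is real, is supported on one side of the Fermi surface, and satisfies the assumptions on $f$ up to constants. We treat the side $e_q>0$ and indicate the changes for $e_q<0$ at the end.

For a family of vectors we put $\|\Theta\|_m^2:=\int_qm(q)^2\|\Theta_q\|^2$, and we write $\Theta\approx\Theta'$ if $\|\Theta-\Theta'\|_m\le C\alpha^{3/4}M^{-3}$. Theorem~\ref{thm:fermi} gives $\|a\Psi\|_m^2\prec\alpha^{3/2}M$. So it suffices to compute $\|\Theta\|_m^2$ for some $\Theta\approx-a\Psi$. By \eqref{eq:eom} and Proposition~\ref{prop:energy},
\begin{equation}\label{eq:aq}
-a_q\Psi\approx\int_0^Te^{-t(K+e_q)}R_q\Psi\di t\;.
\end{equation}
Here $\|e^{-tK}\|\le2$, and the operator acting on $R_q\Psi$ has norm at most $CM/\kappa$. So we may drop any part of $R_q\Psi$ whose squared norm $\|\cdot\|_m^2$ is $\prec\alpha^{5/2}M^{-9}$.

\step{Reduction of the vertex} Recall that $R_q$ is a Fourier mode of $\phi\psi$. We split the momenta of $\psi$ into
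\[
D_1:=\{|p|>\Lambda\}\;,\quad D_2:=\{1<|p|\le\Lambda\}\;,\quad D_3:=\{-E\le e_p\le0\}\;,\quad D_4:=\{e_p<-E\}\;.
\]
The kernel of $(|k|^2+\Lambda^2)^{-2}$ is the periodization of $e^{-\Lambda|x|}/8\pi\Lambda$. It is at most $1/\Lambda$ times the kernel for $\Lambda=1$. Hence \eqref{eq:energy} gives $\int_{|k|\ge\Lambda/2}\hat v^2S\le C\alpha^2/\Lambda$. By \eqref{eq:Rq} and $\int_qm^2\le C\kappa M$, we may drop $\phi\psi_{D_1}$.

By \eqref{eq:planch}, the part $\phi\psi_{D_2}$ has norm at most
\[
C\Big\|\int w_{1/2}\,\phi\,\psi_{D_2}\Psi\Big\|\le C\sup_x\|X(0)\psi_{D_2}(x)\Psi\|\;.
\]
So it may be dropped by \eqref{eq:Xc}.

For $\phi_{>b}\psi_{D_3}$ we use \eqref{eq:Rq} with $|\hat u(k)|\le\hat v(k)1(|k|\ge b/2)1_{D_3}(q-k)$. H\"older's inequality gives $|u|_*\le C\alpha E^{1/4}$. Moreover $\int_qm(q)^21_{D_3}(q-k)\le C\kappa ME/|k|\le C\kappa M^{-9}$, so this part may be dropped too.

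We are left with $\phi\psi_{D_4}$ and $\phi_{\le b}\psi_{D_3}$. Moving the potential to the right of the field changes the $q$-th mode by $O(\alpha)\,a_q$, which may be dropped.

\step{Propagation in imaginary time} Let $|\hat g|\le1_{\BF}$ and $g_t:=e^{th}g$, so that $\|g_t\|_{H^2}\le Ct^{-1/2}$. By \eqref{eq:eom},
\begin{align*}
e^{-tK}a(g)&=a(g_t)e^{-tK}+\int_0^te^{-(t-s)K}R(g_s)e^{-sK}\di s\;,\\
a^*(g)e^{-tK}&=e^{-tK}a^*(g_t)+\int_0^te^{-sK}R(g_s)^*e^{-(t-s)K}\di s\;.
\end{align*}
By \eqref{eq:Rf} and \eqref{eq:Xphi}, both integrals, when applied to $\phi(y)\Psi$ or $\phi_{\le b}(y)\Psi$, have norm
\begin{equation}\label{eq:duhamel}
\prec\sqrt T\,\alpha^{3/2+c_0}=M\alpha^{5/4+c_0}\;.
\end{equation}
We use the first identity with $\hat g=1_{D_3}$ and with $\hat g=1_{D_4}$. By \eqref{eq:planch} and \eqref{eq:duhamel}, the integrals contribute $\prec M^3\alpha^{3/4+c_0}$ to \eqref{eq:aq}. For $\hat g=1_{D_4}$ we have $\|g_t\|_2^2\le Ct^{-1}e^{-tE}$. So the main term for $D_4$ contributes at most
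\[
C\|\phi(0)\|_2\int_0^T\|g_t\|_2\di t\prec\alpha E^{-1/2}=\alpha^{3/4}M^{-7/2}\;.
\]
With $\lambda:=e_q-e_{q-k}$, we conclude that
\[
-a_q\Psi\approx\Theta_q:=\int_k\zeta(k/b)\hat v(k)1_{D_3}(q-k)\,a_{q-k}\int_0^Te^{-t(K+\lambda)}\rho_k\Psi\di t\;.
\]

\step{Computation of the norm} The vectors $\Theta_q$ have different total momenta, so $\|\Theta\|_m=\|L^{-3/2}\sum_qm(q)\Theta_q\|$. For $p\in D_3$, we expand $k\mapsto\zeta(k/2b)m(p+k)e^{-t(e_{p+k}-e_p)}$ into plane waves $e^{ik\cdot y}$. By the assumptions on $m$, this gives
\[
L^{-3/2}\sum_qm(q)\Theta_q=\int_0^T\!\!\int a(g_{t,y})\,\xi_{t,y}\di y\di t\;,\qquad\xi_{t,y}:=e^{-tK}\phi_{\le b}(y)\Psi\;,
\]
where $\hat g_{t,y}$ is supported in $D_3$ and $\int\|\hat g_{t,y}\|_\infty\di y\le M^C$. In the squared norm we use
\[
\ev{a(g)\xi,a(g')\xi'}=\ev{g',g}\ev{\xi,\xi'}-\ev{a^*(g')\xi,a^*(g)\xi'}\;.
\]
For $|\hat g|\le1_{D_3}$ we have $\|[a^*(g_t),\phi_{\le b}(y)]\|\le C\alpha b$. So the second Duhamel identity, \eqref{eq:duhamel}, and \eqref{eq:Xc} give $\|a^*(g)\xi_{t,y}\|\prec M\alpha^{5/4+c_0}$. Hence the last term contributes at most $M^C\alpha^{3/2+2c_0}$. By momentum conservation, the contraction contributes
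\[
\int_qm(q)^2\int_k\zeta(k/b)^2\hat v(k)^21_{D_3}(q-k)\int\Big(\frac{1-e^{-T(\omega+\lambda)}}{\omega+\lambda}\Big)^2\mu_k(\mathrm d\omega)\;.
\]
Here $c\kappa/M\le\lambda\le\min(2E,3|k|)$, so $k\in\cK$ and the exponential is negligible. We apply \eqref{eq:RPA} for each $q$, with a total error $\prec M^C\alpha^{3/2}P^{-8}$. This yields
\begin{equation}\label{eq:almost}
\int_qm(q)^2n_q=\int_qm(q)^2\int_k\zeta(k/b)^2\hat v(k)^21_{D_3}(q-k)\,I(k,\lambda)+O(\alpha^{3/2}M^{-2})\;.
\end{equation}

\step{Evaluation of the integral} The right side is explicit, so we pass to $L\to\infty$. With $x:=\lambda/2|k|$, the measure $\int_k$ becomes $(4\pi^2|q|)^{-1}\iint|k|^2\di|k|\di x$. Since $|I|\le C/\lambda$, the momenta $|k|>E/3$ contribute $\prec\alpha^2/E^2=\alpha M^{-14}$ to the inner integral. For $|k|\le E/3$, the two cutoffs reduce to the condition $q-k\in\BF$. So $x$ runs from $x_0:=|e_q|/2|k|$ to $x_1:=|q|-|k|/2=1+O(E)$. We substitute $\nu=2|k|\mu$ in \eqref{eq:Pi} and find
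\[
\hat v^2I=\frac{\hat v}{2\pi|k|}\int_0^\infty\frac{x^2-\mu^2}{(x^2+\mu^2)^2}\,\frac{\hat v\Pi}{1+\hat v\Pi}\di\mu\;.
\]
After integration over $x$, the inner integral in \eqref{eq:almost} becomes
\[
\frac\alpha{8\pi^3|q|}\int\frac{\di|k|}{|k|}\int_0^\infty\Big[\frac{x_0}{x_0^2+\mu^2}-\frac{x_1}{x_1^2+\mu^2}\Big]\frac{\hat v\Pi}{1+\hat v\Pi}\di\mu\;,
\]
where $|k|\le E/3$ and $x_0\le x_1$. By \eqref{eq:lindhard}, $\hat v\Pi=\kTF^2|k|^{-2}Q(\mu)(1+O(E))$. Replacing $|q|$, $x_1$, and the factor $1+O(E)$ by one costs $\prec\alpha E$. Extending the integral to $|k|>E/3$ costs $C\alpha M^{-14}$. We finally substitute $\mu\to x_0\mu$ in the first term and measure $|k|$ in units of $\kTF$. The result is $\frac\alpha{8\pi^3}\cD(|e_q|/2\kTF)$, which proves \eqref{eq:main2} for $e_q>0$.

\step{Inside the Fermi ball} We start from $(K+|e_q|)a_q^*\Psi=R_q^*\Psi$, where $R_q^*$ is a mode of $\psi^*\phi$, and we interchange $a$ and $a^*$. The set $D_1$ is unchanged. We now take $D_2:=\BF$, $D_3:=\{0<e_p\le E\}$, and $D_4:=\{e_p>E,\ |p|\le\Lambda\}$. This time it is the term with $D_2$ that has to be reordered, at the cost of $O(\alpha)\,a_q^*$. The Duhamel identities hold with $g_t:=e^{-th}g$, up to the sign of the integrals. In the bounds on $\|g_t\|_2^2$, the factor $t^{-1}$ becomes $t^{-1}+t^{-3/2}$, and $\|g_t\|_{H^2}\le C\Lambda^2\|g_t\|_2$. This affects only the powers of $M$ that accompany $\alpha^{c_0}$. Finally, $\lambda=e_{q-k}-e_q$ and $x_1=|q|+|k|/2$. All other steps are the same.
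\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Z}]
Since $Q$ is decreasing, the integrand in \eqref{eq:D} is non-negative and increases as $s\downarrow0$. By monotone convergence,
\[
\lim_{s\downarrow0}\cD(s)=\cD(0)=-\frac12\int_0^\infty\frac{\log Q(\mu)}{1+\mu^2}\di\mu\;.
\]
We approximate the indicator functions of the two shells from above and from below by smooth functions, with transition layers of width $\kappa/M\ll\Delta$. Since $n_q\ge0$ and $\Delta/\kTF\to0$, Theorem~\ref{thm:DV} gives $\bar n_\pm=\frac\alpha{8\pi^3}\cD(0)+o(\alpha)$. Inserting $\alpha=8\pi(4/9\pi)^{1/3}r_s$ yields \eqref{eq:Z}.
\end{proof}

\end{document}
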